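\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{corol}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{ques}[theo]{Question}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\VV}{\mathbb V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\FT}{\mathrm{FT}}
\DeclareMathOperator{\Hom}{Hom}
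\DeclareMathOperator{\Rep}{Rep}

\title{Kernel vertex algebras for S-duality and their quasi-lisse limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For each simple Lie algebra $\fg$ and positive integer $n$, gauge theory predicts a family of kernel vertex algebras with a good large level limit. Creutzig, Gaiotto and Linshaw found this family for $\fsl_2$ and $n=2$. We treat all $\fg$ and $n$. We find the exact set of levels at which the kernel is a simple vertex algebra, show that all its quantum Hamiltonian reductions are simple, and compute the limit.

After its central currents are set to zero, the limit is a simple vertex algebra whose associated variety is the nilpotent cone. Its principal reduction is the Feigin--Tipunin algebra. It follows that the logarithmic $W$-algebras $W(p)_Q$ are simple and $C_2$-cofinite for every simply-laced root lattice $Q$ and every $p\geq2$.
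\end{abstract}

\section{Introduction}

Junctions of boundary conditions in four-dimensional gauge theory carry vertex algebras, and S-duality predicts their structure \cite{CG}. Creutzig, Gaiotto and Linshaw \cite{CGL} confirmed these predictions for the duality $ST^2S$ of the $SU(2)$ theory, by computing branching rules of the large and small $N=4$ superconformal algebras. Here we prove them for every simple Lie algebra and every positive power of $T$, and we determine the associated variety of the algebra that appears at infinite level.

\subsection{Predictions from gauge theory}

Let $\fg$ be a simple Lie algebra with simply connected group $G$, Weyl group $W$, lacing number $r^\vee$, weight lattice $P$ and root lattice $Q$. For $\Lambda\subset P$ let $\Lambda^+$ be the set of dominant weights in $\Lambda$. We normalize the invariant form so that \emph{short} roots have squared length $2$, and put
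\[
d_\alpha=\tfrac12(\alpha,\alpha),\qquad \Delta_\lambda=\tfrac12(\lambda,\lambda+2\rho).
\]
Then $\Delta_\lambda\in\ZZ$ for $\lambda\in Q$. We record a noncritical level $k$ by the parameter
\[
t=\frac1{r^\vee\kappa},\qquad \kappa=k+h^\vee .
\]
Let $E_\lambda$ be the irreducible $\fg$-module of highest weight $\lambda\in P^+$, and $E_{\lambda^*}$ its dual. Let $\VV^t_\lambda$ be the Weyl module with top space $E_\lambda$. Its lowest conformal weight is $t\Delta_\lambda$, and $\VV^t=\VV^t_0$ is the universal affine vertex algebra. For an integer $n\geq1$ and $t\neq0,n$ set
\[
A^n_t=\bigoplus_{\lambda\in Q^+}\VV^t_\lambda\otimes\VV^{n-t}_\lambda,\qquad
Y^n=\bigoplus_{\lambda\in Q^+}E_\lambda\otimes\VV^n_\lambda .
\]
For simply-laced $\fg$, the module $A^n_t$ is the kernel $A^n[\fg,\kappa]$ of \cite{CGL}. The predictions listed in \cite[\S1.1]{CGL} are the following.
\begin{itemize}
\item For generic $t$, the module $A^n_t$ is a simple vertex algebra.
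\item Its quantum Hamiltonian reductions on either or both factors are simple.
\item As $\kappa\to\infty$ it tends to $Z\otimes Y^n$, with $Z$ a commutative vertex algebra.
\end{itemize}
Creutzig, Nakatsuka and Sugimoto \cite{CNS} further proposed that the affine analogues of the Feigin--Tipunin algebras $W(p)_Q$ have the nilpotent cone $\cN$ as associated variety. They pointed out that this should settle the conjecture that $W(p)_Q$ is $C_2$-cofinite. We shall see that $Y^p$ plays this role.

\subsection{Results}

Our first main result, Theorem \ref{thm:Y}, constructs $Y^n$ inside a free field algebra. It allows $Q$ to be replaced by a larger lattice, and for $\fsl_2$ and $n=2$ it recovers the branching rule of \cite[Theorem 2.5]{CGL}. The second, Theorem \ref{thm:X}, computes the associated variety. Theorems \ref{thm:red} and \ref{thm:FT} describe the reductions of $Y^n$, and Theorems \ref{thm:kernel} and \ref{thm:limit} treat the kernels. Call $t\in\CC$ \emph{good} if it is irrational or an integer. For every simple $\fg$ and every $n\geq 1$ we obtain the following.
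\begin{enumerate}
\item $A^n_t$ is a simple conformal extension of $\VV^t\otimes\VV^{n-t}$ if and only if $t$ is good. In that case all its quantum Hamiltonian reductions are simple.
\item The kernel has a form that is free over $\CC[[1/\kappa]]$, and its fibre at $\kappa=\infty$ is $Z\otimes Y^n$.
\item $Y^n$ is a simple, finitely strongly generated vertex algebra with associated variety $\cN$. In particular it is quasi-lisse.
\item Every reduction of $Y^n$ is simple and quasi-lisse. The principal one is the Feigin--Tipunin algebra. Hence $W(p)_Q$ is simple and $C_2$-cofinite for all simply-laced $Q$ and all $p\geq2$.
\end{enumerate}
The family in (2) is formal in $1/\kappa$, and we do not prove that it converges. We also do not address the conjectured equivalence between $W(p)_Q$-modules and modules for a small quantum group.

\subsection{Earlier work and methods}

For irrational $t$, Moriwaki \cite{Mo} constructed $A^n_t$ when $n$ is even or $\fg$ has type $A$, $B$ or $C$. The level shift equivalence of Creutzig, Dhillon and Nakatsuka \cite{CDN} covers types $ADE$. So at irrational $t$ the existence statement in (1) is new only for $F_4$ and $G_2$ with $n$ odd. The problem of finding large level limits in higher rank is raised in \cite{CN}, and Feigin and Lentner \cite{FL} study the vertex algebras with large centre that should arise.

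For $\fsl_2$, the algebra $Y^n$ was constructed and decomposed in \cite{Ad,ACGY}, and shown to be quasi-lisse in \cite{CNS}. The triplet algebras are $C_2$-cofinite by \cite{AM}. In higher rank, Sugimoto \cite{Su1} proved the geometric construction of $W(p)_Q$ proposed in \cite{FT}. Its simplicity and its decomposition over the principal $W$-algebra were known for $p\geq h-1$, with $h$ the Coxeter number \cite{Su1,Su2}; see \cite{LS} for other types. To our knowledge (3), and $C_2$-cofiniteness in general rank, have remained open.

The main new idea is the proof of (3). A point of the associated variety gives a Laurent polynomial solution of the irregular Knizhnik--Zamolodchikov (KZ) equation of \cite{FMTV}. We bound its degree from above using Li's filtration and from below using the equation. At a nonzero semisimple point the two bounds are incompatible.

Several other steps follow known patterns. The free field construction extends that of \cite{Ad}. The reduction of screening operators to rank one is from \cite{FT,Su1}. The use of equivariant $W$-algebras to prove simplicity follows \cite{CN}. The gluing construction is that of \cite{CKM,Mo}, and the deformation argument is Drinfeld's \cite{Dr}.

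\section{The limit algebra}

\subsection{Weyl modules}

We call a smooth $\hat\fg$-module \emph{integrable} if the action of $\fg[[z]]$ integrates to $G[[z]]$. The next proof is a determinant count in the style of \cite{KK,GK}.

\begin{lemma}\label{lem:weyl}
Let $t\neq0$ be good. Then every $\VV^t_\lambda$ is irreducible, and every integrable module at this level is a direct sum of Weyl modules.
\end{lemma}

\begin{proof}
Fix $\lambda$ and let the level vary, with coordinate $s=r^\vee\kappa\in\CC$. Let $D_\eta(s)$ be the determinant of the contravariant form on the weight space $\eta$ of the Weyl module. Here $\eta$ records the $\fh$-weight and the depth, and we mark the depth by $q$. Write $\chi_\mu/\Pi$ for the character of a Weyl module, where $\chi_\mu$ is defined for all $\mu\in P$ by Weyl's formula.

In a PBW basis built from orthogonal bases of $\fg$ and $E_\lambda$, the top power of $s$ in $D_\eta$ comes from the diagonal. So $\deg D_\eta$ is the total length of the basis monomials, and
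\begin{equation}\label{eq:deg}
\sum_\eta \deg D_\eta\; e^\eta=\frac{\chi_\lambda}{\Pi}\sum_{\alpha}\sum_{r,m\geq1}e^{r\alpha}q^{rm}=\frac1\Pi\sum_\alpha\sum_{r,m\geq1}\chi_{\lambda+r\alpha}\,q^{rm},
\end{equation}
where $\alpha$ runs over the weights of $\fg$ with multiplicity.

The generating function of the orders of vanishing at $s_0$ is the sum of the characters of the submodules in the Jantzen filtration. The Casimir operator shows that it is an integral combination of terms $\chi_\mu q^d/\Pi$ with $d\geq1$ and $\Delta_\mu-\Delta_\lambda=s_0d$. A pair $(\mu,d)$ satisfies this equation for only one $s_0$. Hence the orders at $s_0$ are given by the terms of \eqref{eq:deg} with $\Delta_{\lambda+r\alpha}-\Delta_\lambda=s_0rm$.

For $s_0=1/t$ this says that $\alpha$ is a root and $m=td_\alpha j$, where $j=r+\langle\lambda+\rho,\alpha^\vee\rangle$. There are no such terms if $t$ is irrational. If $t$ is an integer, the terms are $\chi_{\lambda+r\alpha}q^{td_\alpha rj}/\Pi$, indexed by the triples $(\alpha,r,j)$ with $r>0$, $tj>0$ and $j-r=\langle\lambda+\rho,\alpha^\vee\rangle$. Reflection in $\alpha$ gives $\chi_{\lambda+r\alpha}=-\chi_{\lambda-j\alpha}$. So the terms cancel under the involution $(\alpha,r,j)\mapsto(-\alpha,j,r)$ if $t>0$, and under $(\alpha,r,j)\mapsto(\alpha,-j,-r)$ if $t<0$. Thus no $D_\eta$ vanishes at $1/t$.

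An irreducible Weyl module is isomorphic to its contravariant dual. As a $G[[z]]$-module it is therefore coinduced from $G$, and hence injective. So integrable extensions between Weyl modules split. Finally, every integrable module is a sum of quotients of modules with finite Weyl filtrations.
\end{proof}

Put $H^\nu_{\lambda\mu}=\Hom_\fg(E_\lambda\otimes E_\mu,E_\nu)$, and let $t\neq0$ be good. By Lemma \ref{lem:weyl} and \cite{Li1}, each $\phi\in H^\nu_{\lambda\mu}$ defines a unique intertwining operator
\[
\cY^t_\phi:\VV^t_\lambda\otimes\VV^t_\mu\to\VV^t_\nu\{z\}
\]
with top component $z^{t(\Delta_\nu-\Delta_\lambda-\Delta_\mu)}\phi$, and all intertwining operators arise in this way. In PBW bases its coefficients are rational functions of $t$, regular at all good $t\neq0$. We write $\cY_\lambda$ for the operator attached to the pairing $E_\lambda\otimes E_{\lambda^*}\to\CC$.

\subsection{Branching rules}

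Fix $n\geq1$ and a lattice $Q\subset\Lambda\subset P$ on which $n(\cdot,\cdot)$ is integral. Let $V_{\sqrt n\Lambda}=\bigoplus_{\mu\in\Lambda}\pi_\mu$ be the lattice vertex superalgebra of this form. We call $\mu$ the \emph{charge}. The highest vectors $e^\mu\in\pi_\mu$ satisfy
\begin{equation}\label{eq:lattice}
e^\lambda(z)e^\mu=\pm z^{n(\lambda,\mu)}\big(e^{\lambda+\mu}+O(z)\big).
\end{equation}
Write $\fg=\fn_-\oplus\fh\oplus\fn$, let $\mathcal F$ be the $\beta\gamma$-system of rank $\dim\fn$, and put
\[
M=\mathcal F\otimes V_{\sqrt n\Lambda}=\bigoplus_{\mu\in\Lambda}M_\mu .
\]
We use the following facts about the Wakimoto realization \cite[Ch.~6, 7]{Fr}.
\begin{itemize}
\item There is a conformal embedding $\VV^n\subset M_0$, and the $\fn$-currents lie in $\mathcal F$. The module $M_\mu$ has the character of the Verma module of highest weight $\mu$. Its top space has conformal weight $n\Delta_\mu$ and is the dual Verma module of $\fg$ with highest vector $e^\mu$.
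\item $\mathcal F$ contains a second copy $V(\fn)$ of the universal affine vertex algebra of $\fn$. Its generators $e^R_\alpha$ have conformal weight $1$ and $\fh$-weight $\alpha$. The zero modes $S_i$ of the fields $\xi_i=e^R_{\alpha_i}\otimes e^{-\alpha_i}$ annihilate $\VV^n$.
\end{itemize}
Thus the $S_i$ are derivations of $M$ that commute with $\hat\fg$. Let $\bar S_i$ be the zero mode of $e^{-\alpha_i}$ on $V_{\sqrt n\Lambda}$, and let $\sigma_i\in W$ be the simple reflections.

\begin{lemma}\label{lem:inj}
For $V=M$ or $V=V_{\sqrt n\Lambda}$, the map $V\otimes V\to V((z))$, $a\otimes b\mapsto a(z)b$, is injective.
\end{lemma}

\begin{proof}
By locality the kernel is stable under $1\otimes c_{(j)}$ for all $c$ of charge zero. The charge components of $V$ are inequivalent irreducible modules of countable dimension over the charge zero component. By the density theorem, a nonzero kernel would contain a pure tensor $a\otimes b\neq0$. This is impossible because $V$ is simple.
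\end{proof}

\begin{lemma}\label{lem:rankone}
If $m=\langle\mu,\alpha_i^\vee\rangle\geq0$, then $\bar S_i^{\,m}$ is injective on $\pi_\mu$. The kernel of $\bar S_i$ on $\pi_0$ is strongly generated by the Heisenberg fields orthogonal to $\alpha_i$ and a Virasoro field $c\,{:}\alpha_i\alpha_i{:}+c'\partial\alpha_i$ with $c\neq0$.
\end{lemma}

\begin{proof}
The operator acts only on the Fock factor of $\alpha_i$. There it is the long screening operator of the triplet algebra with $p=nd_{\alpha_i}$. Together with the charge, it makes the sum $V$ of the rank one Fock modules of integral charge into a module for a Borel subalgebra of $\fsl_2$. By \cite{AM}, \cite[\S3]{CNS} there is an exact sequence
\[
0\to U\to V\to U'\otimes\CC_{-\omega}\to0,
\]
where $\omega$ is the fundamental weight, $U$ and $U'$ are locally finite $\fsl_2$-modules, and $U^{\fsl_2}$ is the Virasoro vertex algebra. For $p=1$ this holds with $U'=0$, by the Frenkel--Kac construction. Both claims follow from the representation theory of $\fsl_2$.
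\end{proof}

\begin{lemma}\label{lem:hom}
The charge and the operators $f_i\mapsto S_i$ define an action of $\fb=\fh\oplus\fn_-$ on $M$. For $\lambda\in P^+$, the $\fb$-module $\Hom_{\hat\fg}(\VV^n_\lambda,M)$ is $E_\lambda$ if $\lambda\in\Lambda$, and zero otherwise.
\end{lemma}

\begin{proof}
\emph{Serre relations.} Let $i\neq j$ and $m=1-\langle\alpha_j,\alpha_i^\vee\rangle$. Then $(\operatorname{ad}S_i)^mS_j$ is the zero mode of $S_i^m\xi_j\in V(\fn)\otimes\pi_\mu$, where $\mu=-\alpha_j-m\alpha_i$. This vector has conformal weight $1$ and $\fh$-weight $0$, and $\Delta_\mu=0$. Since $-\mu$ is not a root, the vector vanishes.

\emph{Lower bound.} Let $\lambda\in\Lambda^+$. The vector $e^\lambda$ generates $E_\lambda$ in the top of $M_\lambda$, so it defines a homomorphism $\phi_\lambda:\VV^n_\lambda\to M$. The vector $S_i^{\langle\lambda,\alpha_i^\vee\rangle+1}e^\lambda$ has $\fh$-weight $\lambda$ and lies in the top of $M_{\sigma_i(\lambda+\rho)-\rho}$, so it is zero. Hence $U(\fn_-)\phi_\lambda$ is a quotient of $E_\lambda$.

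The character of $\fn$ sending each $e_{\alpha_i}$ to $1$ gives a vertex algebra map $V(\fn)\otimes V_{\sqrt n\Lambda}\to V_{\sqrt n\Lambda}$ that intertwines $S_i$ and $\bar S_i$. Apply Lemma \ref{lem:rankone} along a reduced word for the longest element of $W$. It shows that the lowest weight vector of $E_\lambda$ has nonzero image. This vector spans the socle of the $\fb$-module $E_\lambda$, so $U(\fn_-)\phi_\lambda\cong E_\lambda$.

\emph{Upper bound.} Choose $\nu\in\fh^*$ with $\langle\nu,\alpha^\vee\rangle\notin\QQ$ for all roots $\alpha$. By \cite{KK}, the Wakimoto modules $M_\nu$ and $M_{\mu+\nu}$ are irreducible Verma modules for all $\mu\in\Lambda$. Let $\cY:M_\mu\otimes M_\nu\to M_{\mu+\nu}\{z\}$ be the free field intertwining operator. It satisfies $\cY(a,z)\neq0$ for $a\neq0$, because $M_\mu$ is an irreducible $M_0$-module. To $\phi:\VV^n_\lambda\to M_\mu$ attach the functional
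\[
E_\lambda\ni u\longmapsto\big\langle (e^{\mu+\nu})^*,\,\cY(\phi(u),1)\,e^\nu\big\rangle ,
\]
which is supported on the weight space $E_\lambda[\mu]$. We have $[J_m,\cY(\phi(u),z)]=z^m\cY(\phi(Ju),z)$ for $J\in\fg$. Since $M_\nu$ and the dual of $M_{\mu+\nu}$ are generated by their highest vectors, the functional determines all matrix coefficients of $\cY(\phi(u),z)$. It therefore determines $\phi$. So $\dim\Hom_{\hat\fg}(\VV^n_\lambda,M_\mu)\leq\dim E_\lambda[\mu]$, which completes the proof.
\end{proof}

Let $Y\subset M$ be the subspace on which the zero modes of the currents act locally finitely. It is a vertex subalgebra, since zero modes are derivations.

\begin{theo}\label{thm:Y}
The vertex superalgebra $Y$ is simple. The group $G$ acts on it by automorphisms, and as a $G\times\VV^n$-module
\[
Y\cong\bigoplus_{\lambda\in\Lambda^+}E_\lambda\otimes\VV^n_\lambda .
\]
For $\Lambda=Q$ this makes $Y^n$ a simple vertex algebra.
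\end{theo}

\begin{proof}
Each $M_\mu$ has conformal weights bounded below, so $Y$ is integrable. Lemmas \ref{lem:weyl} and \ref{lem:hom} give the decomposition as a $\fb\times\VV^n$-module, and the action of $\fb$ extends to $G$. Each product $Y\otimes Y\to Y$ is a $\fb$-linear map of locally finite $\fg$-modules, so it is $G$-equivariant.

Let $g_i\in E_\lambda$ and $g_i^*\in E_{\lambda^*}$ be dual bases. The following sum takes values in $Y^G=\VV^n$ and is an intertwining operator, so
\begin{equation}\label{eq:pair}
\sum_i(g_i\otimes a)(z)\,(g_i^*\otimes b)=c_\lambda\,\cY_\lambda(a,z)b .
\end{equation}
By Lemma \ref{lem:inj} it is nonzero for all $a,b\neq0$. In particular $c_\lambda\neq0$.

The weight zero space of $Y$ is spanned by the vacuum. So $Y$ has a unique maximal ideal, and this ideal is $G$-stable. If it were nonzero it would contain some $E_{\lambda^*}\otimes b$, and by \eqref{eq:pair} it would meet $\VV^n$. But $\VV^n$ is simple.
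\end{proof}

For $\fg=\fsl_2$, $n=2$ and $\Lambda=P$, the algebra $M$ is the $\beta\gamma bc$-system, and $Y$ is the small $N=4$ algebra of central charge $-9$ in the realization of \cite{Ad}.

\subsection{The associated variety}

For a vertex superalgebra $V$ let $F^pV$ be Li's filtration \cite{Li2}. It satisfies
\[
F^0V=V,\qquad F^1V=C_2(V),\qquad (F^pV)_{(j)}F^qV\subset F^{p+q-j-1}V .
\]
Put $R_V=V/F^1V$. The associated variety $X_V$ is its reduced spectrum.

Let $H_f$ be quantum Hamiltonian reduction for a nilpotent $f\in\fg$ and the Dynkin grading, and let $\mathbb S_f$ be the Slodowy slice. By Arakawa \cite{Ar1}, \cite[\S6]{Ar2}, the reduction of an integrable module is concentrated in degree zero. Moreover, if $V$ is a non-negatively graded conformal vertex (super)algebra that is integrable over an affine subalgebra, then
\begin{equation}\label{eq:arakawa}
R_{H_f(V)}\cong R_V\otimes_{\CC[\fg^*]}\CC[\mathbb S_f].
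\end{equation}
The conformal weights of $H_f(\VV^t_\lambda)$ lie in $t\Delta_\lambda-\lambda(h/2)+\frac12\ZZ_{\geq0}$, where $h$ is the dominant neutral element for $f$. Since $\lambda(h/2)\leq\lambda(\rho^\vee)\leq(\lambda,\rho)$, we obtain:
\begin{equation}\label{eq:pos}
\text{if $t\in\ZZ_{>0}$ and $\lambda\neq0$, all conformal weights of $H_f(\VV^t_\lambda)$ are positive.}
\end{equation}
The weight zero space of the $W$-algebra $H_f(\VV^t)$ is spanned by the vacuum.

\begin{theo}\label{thm:X}
The algebra $Y$ is finitely strongly generated and $X_Y=\cN$.
\end{theo}

\begin{proof}
\emph{Step 1: finiteness.} Let $T_\lambda=E_\lambda\otimes E_\lambda$ be the top of the summand $\lambda$. It contains $e^\lambda$ and is irreducible under $G\times G$, where the second factor integrates the zero modes of the currents. Both factors act on $Y$ by automorphisms, so they preserve each $F^pY$.

As a $\CC[\fg^*]$-module, $R_Y$ is generated by the images of the $T_\lambda$. Nonzero dominant weights satisfy $(\lambda,\mu)>0$. So \eqref{eq:lattice} gives $e^{\lambda+\mu}\in F^1Y$, and hence $T_{\lambda+\mu}\subset F^1Y$. The monoid $\Lambda^+$ is finitely generated. Therefore $R_Y$ is finite over $\CC[\fg^*]$, and $Y$ is finitely strongly generated.

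For $\lambda\neq0$ we have $(e^\lambda)^2=0$ in $R_Y$, so $T_\lambda$ maps into the nilradical. Thus $X_Y$ is a closed $G$-stable subvariety of $\fg^*\cong\fg$.

\emph{Step 2: a two-point function.} Suppose that $X_Y\not\subset\cN$. Passing to a semisimple part, we find a nonzero $x\in X_Y\cap\fh$. Let $\ell:Y\to R_Y\to\CC$ be evaluation at $x$. Choose $\lambda_0\in Q^+$ with $(w\lambda_0)(x)\neq0$ for all $w\in W$, and put $\lambda=N\lambda_0$ with $N$ large. Define a functional $\Psi(z)$ on $E_\lambda\otimes E_{\lambda^*}$ by
\[
\Psi(z)(u\otimes u')=\ell\big(\cY_\lambda(u,z)u'\big).
\]
It is nonzero, since its lowest term is the invariant pairing.

By \eqref{eq:lattice} and induction on $N$, the vectors $e^\lambda$ and $e^{\lambda^*}$ lie in $F^mY$ with $m=\frac12nN(N-1)|\lambda_0|^2$. So do $T_\lambda$ and $T_{\lambda^*}$. By \eqref{eq:pair}, the coefficient of $z^j$ in $\cY_\lambda(u,z)u'$ then lies in $F^{2m+j}Y$. Hence $\Psi$ is a Laurent polynomial, and its degree $d$ satisfies
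\begin{equation}\label{eq:upper}
d/n\leq-N(N-1)|\lambda_0|^2 .
\end{equation}

\emph{Step 3: the KZ equation.} Let $J^a,J_a$ be dual bases of $\fg$ and $\Omega=\sum_aJ^a\otimes J_a$. On top vectors $L_{-1}u=n\sum_aJ^a_{-1}J_au$. Also $\ell(J_{-1}b)=(x,J)\,\ell(b)$, and $\ell(J_{-j}b)=0$ for $j\geq2$. Therefore
\[
\Psi'(z)=n\,\Psi(z)\circ\Big(x\otimes1+\frac\Omega z\Big).
\]
Write $\Psi=\Psi_0z^d+\Psi_1z^{d-1}+\cdots$. The two highest orders give
\[
\Psi_0\circ(x\otimes1)=0,\qquad (d/n)\,\Psi_0=\Psi_1\circ(x\otimes1)+\Psi_0\circ\Omega .
\]
Let $U$ be the kernel of $x$ on $E_\lambda$, so that $E_\lambda=U\oplus xE_\lambda$. By the first equation, $\Psi_0$ vanishes on $xE_\lambda\otimes E_{\lambda^*}$ and is nonzero on $U\otimes E_{\lambda^*}$. Let $\fl$ be the centralizer of $x$, with Casimir tensor $\Omega_\fl$. Root vectors outside $\fl$ map $U$ into $xE_\lambda$. So on $U\otimes E_{\lambda^*}$ the second equation reads $(d/n)\Psi_0=\Psi_0\circ\Omega_\fl$. Thus $d/n$ is an eigenvalue of $\Omega_\fl$ on this space.

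Consider the points of the convex hull of $W\lambda_0$ that vanish on $x$. They form a compact set containing no vertex. By strict convexity of the norm, they have norm at most $\theta|\lambda_0|$ for some $\theta<1$ independent of $N$. So the weights of $U$ have norm at most $\theta N|\lambda_0|$, while those of $E_{\lambda^*}$ have norm at most $N|\lambda_0|$.

The Casimir element $C$ of $\fl$ acts on an irreducible module of highest weight $\mu$ by $(\mu,\mu+2\rho_\fl)\geq0$. We have $2\Omega_\fl=C_{12}-C\otimes1-1\otimes C$, where $C_{12}$ is the diagonal action, and the three terms commute. Hence
\[
d/n\geq-\tfrac12(1+\theta^2)N^2|\lambda_0|^2-O(N).
\]
For large $N$ this contradicts \eqref{eq:upper}. So $X_Y\subset\cN$.

\emph{Step 4: equality.} Let $f$ be principal. By \eqref{eq:pos}, the algebra $H_f(Y)$ is non-negatively graded and nonzero, so $R_{H_f(Y)}\neq0$. By \eqref{eq:arakawa}, $X_Y$ meets $\mathbb S_f$. Since $\cN\cap\mathbb S_f=\{f\}$, it contains the closure of the orbit of $f$, which is $\cN$.
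\end{proof}

\subsection{Quantum Hamiltonian reductions}

The operator $\cY_\lambda$ induces an intertwining operator
\[
\bar\cY_\lambda:H_f(\VV^t_\lambda)\otimes H_f(\VV^t_{\lambda^*})\to H_f(\VV^t)\{z\}.
\]
We allow $f=0$, in which case $H_f$ is the identity.

\begin{lemma}\label{lem:nondeg}
Let $t\neq0$ be good. For each homogeneous $b\neq0$ there is an $a$ such that $\bar\cY_\lambda(a,z)b$ has nonzero vacuum coefficient. In particular $H_f(\VV^t)$ is simple.
\end{lemma}

\begin{proof}
Let $\mathcal D=U(\hat\fg)\otimes_{U(\fg[[z]])}\CC[G[[z]]]$ be the algebra of chiral differential operators on $G$ with parameter $t$. It has a second, commuting, integrable action of $\hat\fg$ with parameter $-t$, in which $\fg[[z]]$ acts by translations on $\CC[G[[z]]]$ \cite{AG}. For this action $\Hom_{\fg[[z]]}(E_{\lambda^*},\mathcal D)=\VV^t_\lambda$. So Lemma \ref{lem:weyl} gives
\[
\mathcal D=\bigoplus_{\lambda\in P^+}\VV^t_\lambda\otimes\VV^{-t}_{\lambda^*}.
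\]
The product of the summands $\mu$ and $\lambda^*$ has no component in the summand $0$ unless $\mu=\lambda$. In that case the component is a multiple of $\cY_\lambda\otimes\cY_{\lambda^*}$.

The equivariant $W$-algebra $H_f(\mathcal D)$ is simple at every level \cite[\S6]{Ar2}. Take $0\neq v\in\VV^{-t}_\lambda$. The ideal generated by $b\otimes v$ is spanned by the products $c_{(j)}(b\otimes v)$, and it contains the vacuum. The first claim follows, and the second is the case $\lambda=0$.
\end{proof}

\begin{theo}\label{thm:red}
For every nilpotent $f$, the algebra $H_f(Y)=\bigoplus_{\lambda\in\Lambda^+}E_\lambda\otimes H_f(\VV^n_\lambda)$ is simple and quasi-lisse, with associated variety $\cN\cap\mathbb S_f$. For principal $f$ it is $C_2$-cofinite.
\end{theo}

\begin{proof}
By \eqref{eq:pos} there is a unique maximal ideal, and it is $G$-stable. If it were nonzero it would contain some $E_{\lambda^*}\otimes b$ with $b\neq0$ homogeneous. By \eqref{eq:pair} and Lemma \ref{lem:nondeg} it would then contain the vacuum. The remaining claims follow from Theorem \ref{thm:X} and \eqref{eq:arakawa}.
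\end{proof}

Now take $\Lambda=Q$ and $f$ principal. Then $H_f(\mathcal F)=\CC$, so $H_f(M)=V_{\sqrt nQ}$. The operator $S_i$ induces a nonzero multiple of $\bar S_i$, and $e^\mu$ acquires conformal weight $n\Delta_\mu-\mu(\rho^\vee)$; see \cite[Ch.~8]{Fr}, \cite[\S5]{ACL}. The conformal weight spaces are now finite-dimensional, so the action of $\fb$ integrates to the Borel subgroup $B$. The Feigin--Tipunin algebra is
\[
\FT=H^0\big(G/B,\;G\times_BV_{\sqrt nQ}\big)=\big(\CC[G]\otimes V_{\sqrt nQ}\big)^B .
\]

\begin{theo}\label{thm:FT}
For principal $f$ there is a $G$-equivariant isomorphism of conformal vertex algebras $H_f(Y^n)\cong\FT$.
\end{theo}

\begin{proof}
The inclusion $Y^n\subset M$ induces a $B$-equivariant conformal homomorphism $H_f(Y^n)\to V_{\sqrt nQ}$. By Frobenius reciprocity this lifts to a $G$-equivariant homomorphism $H_f(Y^n)\to\FT$, which is injective by Theorem \ref{thm:red}. Write
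\[
\FT=\bigoplus_{\lambda\in Q^+}E_\lambda\otimes K_\lambda,\qquad K_\lambda=\Hom_B(E_\lambda,V_{\sqrt nQ})\subset\pi_\lambda .
\]
We must show that the inclusions $H_f(\VV^n_\lambda)\subset K_\lambda$ are equalities.

First let $\lambda=0$. Filter $\pi_0$ by polynomial degree, so that leading terms are functions on jet spaces $J_m\fh$. By Lemma \ref{lem:rankone}, the leading term of an element of $K_0$ descends to $J_m(\fh/\sigma_i)$ for every $i$. So it is $W$-invariant, and it descends to $J_m(\fh/\sigma)$ for every reflection $\sigma$. The map $\fh\to\fh/W$ is an \'etale $W$-cover off the walls, and $\fh/\sigma\to\fh/W$ is \'etale at general points of the wall of $\sigma$. The leading term therefore descends to the complement of a set of codimension two in the affine space $J_m(\fh/W)$, and hence to all of it. Thus the character of $K_0$ is bounded by that of $\CC[J_\infty(\fh/W)]$. The latter is the character of $H_f(\VV^n)$, so $K_0=H_f(\VV^n)$. This algebra is simple by Lemma \ref{lem:nondeg}.

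Next, evaluation at the base point embeds $\FT$ in $V_{\sqrt nQ}$, as in \cite{Su1}. Indeed, a nonzero kernel would contain a $B$-eigenvector. That would give a nonzero element of some $K_\lambda$ killing the lowest weight vector of $E_\lambda$, contrary to Lemma \ref{lem:rankone}.

The weight zero space of $\FT$ is spanned by the vacuum. So the last paragraph of the proof of Theorem \ref{thm:Y} applies, with Lemma \ref{lem:inj} for $V_{\sqrt nQ}$, and shows that $\FT$ is simple. By \cite{DLM}, the multiplicity spaces of a compact automorphism group of a simple vertex operator algebra are irreducible over the fixed subalgebra. So each $K_\lambda$ is an irreducible $K_0$-module, and it equals $H_f(\VV^n_\lambda)$.
\end{proof}

For simply-laced $\fg$ and $n=p\geq2$, the algebra $\FT$ is isomorphic to $W(p)_Q$, the joint kernel of the short screening operators on $V_{\sqrt pQ}$ \cite[Main Theorem (1)]{Su1}.

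\begin{corol}
For every simply-laced $\fg$ and every $p\geq2$, the algebra $W(p)_Q$ is simple and $C_2$-cofinite. It decomposes as $\bigoplus_{\lambda\in Q^+}E_\lambda\otimes H_f(\VV^p_\lambda)$, and each $H_f(\VV^p_\lambda)$ is irreducible over the principal $W$-algebra.
\end{corol}

\section{The kernel algebras}

In this section all weights lie in $Q$.

\subsection{Shifting the level}

For irrational $t$ let $\cC(t)$ be the Drinfeld category of finite-dimensional $\fg$-modules with weights in $Q$. Its braiding is the flip composed with $e^{\pi it\Omega}$, and its associator is the KZ associator $\Phi(t)$. The braiding expresses the skew-symmetry of the operators $\cY^t_\phi$, and $\Phi(t)$ relates their products to their iterates \cite{EFK,KL}. By \cite{KL}, $\cC(t)$ is braided equivalent to the corresponding category of type one modules for $U_q(\fg)$ with $q=e^{\pi it}$, and the equivalence preserves highest weights.

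\begin{lemma}\label{lem:assoc}
On each triple tensor product, $\Phi(t)$ is holomorphic and invertible at every integer $m$, and $\Phi(0)=1$. For $m\neq0$, the operator $\Phi(m)$ relates products and iterates of the $\cY^m_\phi$.
\end{lemma}

\begin{proof}
The case $m=0$ is standard. The top component of $\cY^t_\phi(\cdot,1)\cY^t_\psi(\cdot,z)$ is a Frobenius series with leading coefficient $\phi\circ(1\otimes\psi)$. It solves
\[
\Psi'=t\,\Psi\circ\Big(\frac{\Omega_{23}}z+\frac{\Omega_{12}}{z-1}\Big).
\]
Its coefficients are regular at $t=m\neq0$ by Lemma \ref{lem:weyl}. Beyond finitely many terms, the Frobenius recursion has no resonance for $t$ near $m$. So the series converges for $0<|z|<1$ and is holomorphic in $t$. Comparing leading terms shows that these solutions still give a basis at $t=m$. The same holds for iterates at $z=1$, and $\Phi(t)$ is the transition matrix between the two bases. All other matrix coefficients are determined by the top ones through the Ward identities.
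\end{proof}

Thus $\cC(t)$ is defined for all good $t$, and $\cC(0)=\Rep G_{\rm ad}$. For an integer $m$, Taylor expansion also defines $\cC(m+t)$ over $\CC[[t]]$.

A \emph{gluing datum} for $(t,t')$ is a family of nondegenerate tensors $c^\nu_{\lambda\mu}\in H^\nu_{\lambda\mu}\otimes H^\nu_{\lambda\mu}$ defining a unital commutative associative product on $\bigoplus_\lambda E_\lambda\boxtimes E_\lambda$ in $\cC(t)\boxtimes\cC(t')$.

The contravariant forms on the $E_\lambda$ induce nondegenerate forms on the $H^\nu_{\lambda\mu}$. Let $c^\circ$ be the family of their inverses. The operator $\Omega$ is self-adjoint and the KZ associator is group-like, so the adjoint of $\Phi(t)$ is $\Phi(-t)^{-1}$. Hence $c^\circ$ is a gluing datum for $(t,-t)$. The formula $c=(1\otimes\mathsf J)c^\circ$ now identifies gluing data for $(t,t')$ with tensor structures $\mathsf J$ that make the identity functor a braided equivalence $\cC(-t)\to\cC(t')$. We write $\simeq$ for equivalences of this kind.

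\begin{propo}\label{prop:shift}
We have $\cC(t)\simeq\cC(t+m)$ for every good $t$ and every integer $m$. For $m>0$, the equivalence $\cC(0)\simeq\cC(m)$ can be obtained from $Y^m$, and it lifts to an equivalence $\cC(t)\simeq\cC(t+m)$ over $\CC[[t]]$.
\end{propo}

\begin{proof}
\emph{Integer $t$.} For $m>0$, the product on $Y^m$ has the form
\[
(g\otimes a)(z)\,(g'\otimes b)=\sum_{\nu,j}\phi_j(g\otimes g')\otimes\cY^m_{\psi_j}(a,z)b ,
\qquad c^\nu_{\lambda\mu}=\sum_j\phi_j\otimes\psi_j .
\]
If some $c^\nu_{\lambda\mu}$ were degenerate, the product would vanish on a copy of $E_\nu\subset E_\lambda\otimes E_\mu$, contrary to Lemma \ref{lem:inj}. By Lemma \ref{lem:assoc}, the vertex algebra axioms for $Y^m$ say that $c$ is a gluing datum for $(0,m)$. So $\cC(0)\simeq\cC(m)$. Exchanging the two factors gives $\cC(-m)\simeq\cC(0)$.

\emph{Irrational $t$.} It suffices to compare $U_q(\fg)$ with $U_{-q}(\fg)$. We use a sign twist, similar to the one used for type $B$ in \cite{Mo}. Take generators $x_i^\pm$, $K_i$ with
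\[
[x_i^+,x_j^-]=\delta_{ij}\frac{K_i-K_i^{-1}}{q^{d_{\alpha_i}}-q^{-d_{\alpha_i}}},\qquad
\Delta x_i^+=x_i^+\otimes1+K_i\otimes x_i^+,\qquad \Delta x_i^-=x_i^-\otimes K_i^{-1}+1\otimes x_i^- .
\]
Choose a bimultiplicative $\varepsilon:Q\times Q\to\{\pm1\}$ with $\varepsilon(\mu,\mu)=(-1)^{(\mu,\mu)/2}$. Then $\varepsilon(\mu,\nu)\varepsilon(\nu,\mu)=(-1)^{(\mu,\nu)}$. On the weight space $\mu$ of a module, replace $x_i^+$, $x_i^-$, $K_i$ by
\[
\varepsilon(\alpha_i,\mu)\,x_i^+,\qquad \varepsilon(\mu,\alpha_i)\,x_i^-,\qquad(-1)^{(\alpha_i,\mu)}K_i .
\]
Both terms of $[x_i^+,x_j^-]$ are multiplied by $\varepsilon(\alpha_i,\mu)\varepsilon(\mu,\alpha_j)\varepsilon(\alpha_i,\alpha_j)$, so this relation holds with $-q$ in place of $q$. The Serre relations are automatic on finite-dimensional modules. We obtain an equivalence that preserves highest weights.

Multiplication by $\varepsilon(\mu,\nu)$ on tensors of weight $(\mu,\nu)$ intertwines the two coproducts. It is a tensor structure because $\varepsilon$ is bimultiplicative. A braiding between irreducible modules is determined by its value on a cyclic vector, the tensor product of a highest and a lowest weight vector. If their weights are $\mu$ and $\nu$, this value is $q^{(\mu,\nu)}$ times the flip, and our tensor structure changes it by $(-1)^{(\mu,\nu)}$. So the equivalence is braided.

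\emph{Formal $t$.} We follow the uniqueness argument of \cite{Dr}. Transport $\cC(t+m)$ along $\cC(0)\simeq\cC(m)$. We then have two deformations $(\Phi,R)$ and $(\Phi',R')$ of $\Rep G_{\rm ad}$ over $\CC[[t]]$. Both have double braiding $e^{2\pi it\Omega}$, because $\Omega$ is an integer scalar on each isotypic component of $E_\lambda\otimes E_\mu$.

Suppose that they differ by $t^j(\varphi,r)$ modulo $t^{j+1}$, with $j\geq1$. Equality of the double braidings gives $r_{21}=-r$. So a twist by $1\pm t^jr/2$ makes $r=0$. The pentagon and hexagon axioms then give
\[
d\varphi=0,\qquad\varphi_{123}-\varphi_{132}+\varphi_{312}=0,
\]
where $d$ is the Davydov--Yetter differential. The second equation forces the antisymmetrization of $\varphi$ to vanish. Antisymmetrization identifies the Davydov--Yetter cohomology of $\Rep G_{\rm ad}$ with $(\bigwedge^\bullet\fg)^G$; see \cite[\S7.22]{EGNO}. So $\varphi$ is a coboundary, and a second twist makes $\varphi=0$. The new $r$ is again skew, and by the hexagons it is primitive in each argument. Hence $r\in(\bigwedge^2\fg)^G=0$.

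All twists may be taken trivial on the unit object. Their product over all $j$ converges $t$-adically to the required equivalence.
\end{proof}

\subsection{The kernel at finite level}

\begin{theo}\label{thm:kernel}
Let $t\neq0,n$. The module $A^n_t$ admits the structure of a simple conformal extension of $\VV^t\otimes\VV^{n-t}$ if and only if $t$ is good. For good $t$ and any nilpotent $f,f'$, the reduction
\[
\bigoplus_{\lambda\in Q^+}H_f(\VV^t_\lambda)\otimes H_{f'}(\VV^{n-t}_\lambda)
\]
of the algebra constructed below is simple.
\end{theo}

\begin{proof}
Suppose that $t\in\QQ\setminus\ZZ$. One of $t$ and $n-t$ is then a positive rational number that is not an integer. By \cite{GK}, the corresponding affine vertex algebra is not simple. So $\VV^t\otimes\VV^{n-t}$ has a proper nonzero ideal $I$. The ideal generated by $I$ in an extension $A^n_t$ is spanned by the $a_{(j)}b$ with $b\in I$. By skew-symmetry, such a product lies in the same summand as $a$. So this ideal meets the summand $0$ in $I$, and it is proper.

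Now let $t$ be good. Proposition \ref{prop:shift} gives a gluing datum $c^\nu_{\lambda\mu}=\sum_j\phi_j\otimes\psi_j$ for $(t,n-t)$. Define
\begin{equation}\label{eq:glue}
(a\otimes a')(z)\,(b\otimes b')=\sum_{\nu,j}\cY^t_{\phi_j}(a,z)b\otimes\cY^{n-t}_{\psi_j}(a',z)b' .
\end{equation}
Only integral powers of $z$ occur, since $n\Delta_\lambda\in\ZZ$. The vacuum and translation axioms are clear, and commutativity of $c$ gives skew-symmetry.

A matrix coefficient of a product of two fields is a power of $z_1$ times a multivalued holomorphic function of $z_2/z_1\in\mathbb P^1\setminus\{0,1,\infty\}$. By associativity and commutativity of $c$, its expansions at the three punctures are the product, the iterate and the opposite product. These are Laurent series, so the function is rational. This gives the Jacobi identity, as in \cite{CKM}.

We prove simplicity for all $f,f'$ at once, including $f=f'=0$. Every ideal is bigraded by the two Virasoro zero modes. The space of bidegree $(0,0)$ is spanned by the vacuum. For irrational $t$, this holds because the summands $\lambda\neq0$ have irrational weights. For integer $t$, it follows from \eqref{eq:pos}, because one of $t$ and $n-t$ is positive.

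Let $b$ be a bihomogeneous element of an ideal, with a nonzero component in the summand $\lambda^*$. A tensor product of two pairings with no right kernel has no right kernel. Since $c^0_{\lambda\lambda^*}\neq0$, Lemma \ref{lem:nondeg} provides $a$ in the summand $\lambda$ such that $a(z)b$ has nonzero vacuum coefficient. So the ideal contains the vacuum.
\end{proof}

\subsection{The $\kappa\to\infty$ limit}

Let $\mathcal R=\CC[[t]]$. Inside the Weyl module $\VV^t_\lambda$ over $\CC((t))$, let $\cV_\lambda$ be the $\mathcal R$-span of the vectors
\[
(tJ^{a_1}_{-m_1})\cdots(tJ^{a_r}_{-m_r})\,u,\qquad m_i>0,\quad u\in E_\lambda .
\]
Let $\cV'_\lambda$ be the Weyl module over $\mathcal R$ with parameter $n-t$. Put $Z=\cV_0/t\cV_0$. This is the polynomial ring on the $tJ^a_{-m}$, and we write $Z_+$ for its augmentation ideal.

\begin{theo}\label{thm:limit}
The free $\mathcal R$-module $\cA=\bigoplus_{\lambda\in Q^+}\cV_\lambda\otimes_{\mathcal R}\cV'_\lambda$ is a vertex algebra over $\mathcal R$, and $\cA[t^{-1}]$ is a simple vertex algebra structure on $A^n_t$ over $\CC((t))$. The fibre $\cA_0=\cA/t\cA$ contains $Z$ as a central subalgebra. Moreover
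\[
\cA_0\cong Z\otimes Y^n\ \text{ as $G\times\VV^n$-modules},\qquad \cA_0/Z_+\cA_0\cong Y^n\ \text{ as vertex algebras}.
\]
\end{theo}

\begin{proof}
We first show that $\cY^t_\phi$ preserves the lattices $\cV_\lambda$. For $m\geq0$ and $l>0$,
\[
[J_m,tJ'_{-l}]=t[J,J']_{m-l}+m\,\delta_{ml}\,(1-tr^\vee h^\vee)(J,J').
\]
So $\cV_\nu$ is stable under $\fg[z]$. Pair monomials in the positive modes $J_m$ with monomials in the $tJ_{-m}$ by taking top components. Modulo $t$, this pairing is triangular with respect to length and has invertible diagonal blocks. Hence a vector $w$ lies in $\cV_\nu$ if and only if all the $J^{a_1}_{m_1}\cdots J^{a_r}_{m_r}w$ with $m_i>0$ have top component in $\mathcal R\otimes E_\nu$.

Let $a\in\cV_\lambda$ and $b\in\cV_\mu$. Commuting a positive mode past $\cY^t_\phi(a,z)$ produces only non-negative modes acting on $a$ and $b$. So it suffices to consider the top component of $\cY^t_\phi(a,z)b$. The Ward identities trade a factor $tJ_{-m}$ in one argument for $t$ times non-negative modes acting on the other. By induction on depth, the top component is integral, and it is divisible by $t$ if $a$ or $b$ has positive depth. Thus $\cY^t_\phi$ preserves the lattices and reduces to $\phi$ modulo $(t,Z_+)$. The operators $\cY^{n-t}_\psi$ are regular at $t=0$ by Lemma \ref{lem:weyl}.

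By Proposition \ref{prop:shift}, the gluing datum of $Y^n$ lifts to a gluing datum for $(t,n-t)$ over $\mathcal R$. Use it to define a product on $\cA$ by \eqref{eq:glue}. The matrix coefficients of products and iterates of the intertwining operators are holomorphic at $t=0$. This follows from the proof of Lemma \ref{lem:assoc} and the Ward identities just used. So the proof of the Jacobi identity in Theorem \ref{thm:kernel} applies to each Taylor coefficient in $t$. Over $\CC((t))$ the Weyl modules are irreducible, and simplicity follows as before.

The modes $tJ_m$ with $m\geq0$ vanish on $\cA_0$, so $Z$ is central. The zero modes $J_0$ integrate to an action of $G$, and $\cV_\lambda/t\cV_\lambda=Z\otimes E_\lambda$. This gives the first isomorphism. Modulo $(t,Z_+)$, formula \eqref{eq:glue} becomes the product of $Y^n$, which gives the second.
\end{proof}

\begin{rema}
It is asked in \cite[Question 2.9]{CGL} whether the large $N=4$ algebra $V$ of central charge $-6$ is a quasi-lisse family. For generic parameter it is not. Indeed $V$ is strongly generated by its currents and odd fields, so $X_V$ is a Poisson subvariety of $\fsl_2^*\times\fsl_2^*$. Its reduction on one factor is the universal affine vertex superalgebra of $\mathfrak{osp}(1|2)$ \cite[Theorem 2.10]{CGL}. By \eqref{eq:arakawa}, $X_V$ maps onto the other factor, so it has infinitely many symplectic leaves.
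\end{rema}

This remark and Theorem \ref{thm:X} suggest a description at finite level, which we leave open.

\begin{ques}
For good $t$, is the associated variety of $A^n_t$ finite over a fibre product $\fg^*\times_{\fh^*/W}\fg^*$, with the two maps to $\fh^*/W$ suitably rescaled?
\end{ques}

\end{document}
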